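\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\sK}{\mathscr K}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Tr}{\mathrm T}

\title[Hasse principle in odd residue characteristic]{Hasse principle for projective homogeneous spaces over semi-global fields of odd residue characteristic}
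\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be the function field of a curve over a complete discretely valued field whose residue field, possibly imperfect, has characteristic different from $2$. We prove that every projective homogeneous space under every connected reductive $F$-group satisfies the Hasse principle with respect to divisorial valuations. This includes wildly ramified groups, in particular those of type $E_8$ in residue characteristics $3$ and $5$. The proof follows an optimal norm, in the sense of invariant theory, along a sequence of blow-ups.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a complete discretely valued field $K$ with residue field $k$. Let $F$ be a \textit{semi-global} field over $K$, that is, the function field of a smooth, projective, geometrically integral $K$-curve. Write $\Omega$ for the set of \textit{divisorial} valuations of $F$, given by the codimension one points of its regular projective models, and $F_v$ for the completion at $v$. By a projective homogeneous space $X$ under a connected reductive $F$-group $G$ we mean the variety of parabolic subgroups of a given type. The \textit{Hasse principle} for $X$ is the implication
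\[X(F_v)\ne\emptyset\text{ for all }v\in\Omega\implies X(F)\ne\emptyset.\]

For $p$-adic $K$ this implication was conjectured by Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS}. Using the patching method of \cite{HHK1}, they established it for quadrics whenever $\Char k\ne2$. Becher, Grimm and Gupta \cite{BGG} have since reduced the set of valuations needed in that case. Reddy and Suresh \cite{RS} treated algebras of degree prime to $\Char k$. For $\Char k\ne 2$, Wu \cite[1.2]{Wu} treated hermitian spaces over algebras of index at most $2$, and over algebras of period $2$ for certain $k$. Guhan \cite{Gu} reached period $2$ and index $4$. Parimala and Suresh \cite{PS} treated unitary groups over $p$-adic $K$ for good $p$.

The closest earlier result is due to Gille and Parimala \cite[1.1]{GP}. They allow any $G$ and any $k$, provided that $\Char k$ does not divide the order of the automorphism group of the absolute root system. This excludes all primes $p\le n+1$ in type $A_n$, and $2,3,5,7$ in type $E_8$. We remove this condition at every odd prime.

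\begin{thm}[Main]\label{main}
Suppose $\Char k\ne2$. Then the Hasse principle holds for every projective homogeneous space under every connected reductive group over $F$.
\end{thm}

In particular, both alternative hypotheses of \cite[1.2]{Wu} can be dropped.

\begin{cor}
Suppose $\Char k\ne2$. Let $h$ be an $\varepsilon$-hermitian space over a finite-dimensional simple $F$-algebra with involution $(A,\sigma)$ such that $Z(A)^\sigma=F$. The Hasse principle holds for projective homogeneous spaces under $\SU(A,\sigma,h)$ if $\sigma$ is of the first kind, and under $\U(A,\sigma,h)$ otherwise.
\end{cor}

\begin{rem*}
The field $k$ may be imperfect and $F$ may have positive characteristic. If $\Char F=0$, Theorem \ref{main} covers all connected linear groups, since the radical acts trivially on $X$. We do not settle residue characteristic $2$: both Proposition \ref{lift} and Lemma \ref{class} need an odd prime.
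\end{rem*}

Patching, as in \cite{GP}, reduces the problem to non-divisorial valuations. We handle these by the following local theorem. Here divisorial valuations come from codimension one points of blow-ups of $\Spec R_0$.

\begin{thm}\label{local}
Let $R_0\subset R_1\subset\cdots$ be an infinite sequence of quadratic transforms of two-dimensional regular local rings, with fraction field $F$ and residue characteristic $p>2$. Let $X$ be a projective homogeneous space under an absolutely almost simple $F$-group. If $X(F_w)\ne\emptyset$ for all divisorial $w$, then $X(\Frac R_n^h)\ne\emptyset$ for large $n$, where $R_n^h$ is the henselization.
\end{thm}

To prove it, we maximize the volume of a Lie lattice at each valuation on a path of monomial valuations. An integer $a\ge0$ measures the failure of maximality at a closed point. If $a=0$, parabolic subgroups lift (section \ref{s:lift}). A degree count on the projective line forces $a=0$ eventually (section \ref{s:path}), provided that $a$ does not increase on passing to initial forms. This last property is checked in section \ref{s:vertex}.

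Optimizing norms by means of invariant theory is an old idea; see \cite{Bu}. Our paths are those of the valuative tree \cite{FJ}. The use of concavity and integrality along such paths follows Kedlaya \cite{Ked}.

\section{Preliminaries}
\subsection{Norms}
Valuations are additive, with values in $\mathbb R$ or in the lexicographically ordered group $\Q^2$. For a valued field $(L,\nu)$, let $\gr L$ be the associated graded ring and put $\bar L=\Frac(\gr L)$. A bar on an element denotes its initial form.

A \textit{norm} on a finite-dimensional $L$-space $V$ is a function
\[\alpha\Bigl(\sum c_ie_i\Bigr)=\min_i(\nu(c_i)+a_i).\]
We call $(e_i)$ an \textit{orthogonal basis} with \textit{weights} $a_i$, and put $\bar V=\gr_\alpha V\otimes_{\gr L}\bar L$. Norms pass to subspaces, tensor constructions and valued field extensions. Any two norms have a common orthogonal basis, and any flag has an adapted orthogonal basis. For independent vectors we have $\alpha(\bigwedge n_i)\ge\sum\alpha(n_i)$, with equality exactly when they are orthogonal. See \cite{BT} and \cite[ch.~3]{TWa}.

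\subsection{Optimal norms}
Let $N\subset\End(V)$ be a subspace and let $\omega$ generate the line $\bigwedge^{\dim N}N$ in $\bigwedge^{\dim N}\End(V)$. A norm $\alpha$ on $V$ is \textit{optimal} if it maximizes $\alpha(\omega)$. We write $m(\nu)$ for the maximum. The initial form $\bar\omega$ lies in $\bigwedge^{\dim N}\End(\bar V)$. It is \textit{unstable} over a field if all its weights are positive for some cocharacter of $\GL(\bar V)$ defined over that field.

For a discretely valued field $\sK\supset\bar L$, put
\[a(\bar\omega,\sK)=\sup_\Lambda\ \ord_\Lambda(\bar\omega)\in\Z\cup\{\infty\}.\]
Here $\Lambda$ runs over the lattices in $\bar V\otimes\sK$, and $\ord_\Lambda$ is the least valuation of a coordinate with respect to a basis of $\Lambda$. If $\bar\omega$ is unstable over $\sK$, then $a(\bar\omega,\sK)=\infty$.

\begin{lem}\label{opt}
(1) $\alpha$ is optimal if and only if $\bar\omega$ is not unstable over $\bar L$.

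(2) An optimal norm stays optimal over a valued extension $L'$ with $\bar L'/\bar L$ separable.

(3) $a(\bar\omega,\sK)$ is the same for all optimal norms.
\end{lem}

\begin{proof}
(1) If $\alpha'(\omega)>\alpha(\omega)$, take a common orthogonal basis. The difference of the weights is positive on every character occurring in $\bar\omega$, hence so is some integral vector. Conversely, suppose a weighted flag destabilizes $\bar\omega$. Since $\bar\omega$ is homogeneous, so does the flag of its initial subspaces for the grading. Lift a homogeneous adapted basis and move the weights slightly in the given direction. This increases $\alpha(\omega)$.

(2) Instability descends from a separable closure \cite[5.5]{He}, and a separably closed field is existentially closed in its separable extensions. Now use (1).

(3) Take a common orthogonal basis of two optimal norms and average the weights. The resulting norm is optimal. If $\bar\omega'$ is its initial vector, then $\bar\omega'=\lim_{t\to0}\mu(t)\bar\omega$ for a diagonal cocharacter $\mu$, where $\bar\omega$ belongs to either of the two norms. Replacing a lattice by its associated graded for $\mu$ gives $a(\bar\omega',\sK)\ge a(\bar\omega,\sK)$. Conversely, $\ord_\Lambda\mu(t)\bar\omega=\ord_\Lambda\bar\omega'$ for $t\in\sK^*$ close to $0$.
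\end{proof}

\begin{lem}\label{toral}
Let $\lambda$ be a cocharacter of $\GL(V)$ normalizing $N$, with $d\lambda\in N$. Let $N_{>0}$ be the part of $N$ of positive weight. Suppose that $\alpha$ maximizes $\alpha(\omega)$ among norms with weights in a given group containing $\nu(L^*)$. Then there is $h\in d\lambda+N_{>0}$ with $\alpha(h)\ge0$.
\end{lem}

\begin{proof}
Let $\alpha^\lambda$ be the norm induced on the associated graded of $V$ for the filtration of $\lambda$, which we identify with $V$. It has the same weights as $\alpha$. Choose an orthogonal basis $(n_i)$ of $N$ adapted to the filtration, and let $n_i'$ be the component of $n_i$ of lowest weight. Then $\bigwedge n_i'=\bigwedge n_i$ and $\alpha^\lambda(n_i')\ge\alpha(n_i)$. By maximality these are equalities and the $n_i'$ are orthogonal for $\alpha^\lambda$. Write $d\lambda=\sum c_in_i'$. Since $\alpha^\lambda(d\lambda)\ge0$, we can take $h=\sum c_in_i$.
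\end{proof}

\subsection{Three pairs}\label{pairs}
Assume $\Char L\ne2$ and write $\g=\Lie G$. We use the following pairs $(V,N)$.
\begin{enumerate}
\item[(a)] $G=\GL_1(A)$, or $G=\U(A,\sigma)$ with $\sigma$ unitary, where $A$ is central simple over $L$ or over a quadratic extension. Here $N=A$ acts on $V=A$ by left multiplication.
\item[(b)] $G$ is simply connected and $N=\g$. The space $V$ is the twisted form of $\prod\End(V_i)$, with $G$ acting on the left, where the $V_i$ are the fundamental Weyl modules over $\Z$.
\item[(c)] $G$ is adjoint and $V=N=\g$.
\end{enumerate}
In each case $G\subset\GL(V)$ normalizes $N$, and $\g\subset N$.

\begin{lem}\label{ss}
In each case there is a homogeneous $\GL(V)$-invariant polynomial $f$ of positive degree, with coefficients in the prime ring, such that $f(\omega)\ne0$. Hence $\alpha(\omega)\le\nu(f(\omega))/\deg f$ for every norm $\alpha$.
\end{lem}

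\begin{proof}
Otherwise $\omega$ is unstable over an algebraic closure. Kempf's flag \cite{Kem} is stable under $A^*$ in (a) and under $G$ in (b) and (c), so it is stable under $N$. We claim that $N$ acts faithfully on the associated graded space. Then $\omega$ has a nonzero component of weight $0$, a contradiction.

In (a) the kernel of this action is a nilpotent ideal, hence zero. In (b) and (c) it is a $G$-stable ideal of nilpotent operators. If nonzero, it contains a root vector $e_\gamma$, hence the nonzero semisimple element $[e_\gamma,e_{-\gamma}]$. This is absurd.
\end{proof}

\section{Lifting parabolic subgroups}\label{s:lift}
Let $R$ be a regular local ring with fraction field $F$ and residue characteristic $p>2$, dominated by a nontrivial valuation $\nu$. Let $F^+$ be the henselization of $F$ at $\nu$. It contains $F'=\Frac R^h$. Take one of the pairs of \ref{pairs} over $F$. In case (c) we require $p=3$ and that $G$ has type $D_4$, $E_6$, $E_7$ or $E_8$. In type $E_6$ we also require that the vertices $1,3,5,6$ (Bourbaki numbering) belong to the anisotropic kernel over $F^+$.

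\begin{prop}\label{lift}
Suppose that there are a norm $\alpha$ on $V$ for $\nu$ and a free $R$-lattice $\Lambda\subset V$ with the following properties.

(i) For each cocharacter $\lambda$ of $G_{F^+}$ there is $h'\in d\lambda+(\g_{F^+})_{>0}$ with $\alpha(h')\ge0$.

(ii) For each $h'\in\g_{F^+}$ with $\alpha(h')\ge0$ there is $h\in\g$ with $h\Lambda\subset\Lambda$ and $\alpha(h-h')>0$.

Then $X(F^+)\ne\emptyset$ implies $X(F')\ne\emptyset$, for any projective homogeneous space $X$ under $G$.
\end{prop}

\begin{proof}
Let $\mathfrak L$ be the $R^h$-Lie algebra of all $h\in\g_{F'}$ that preserve $\Lambda\otimes R^h$ and satisfy $\alpha(h)\ge0$. Consider centralizers $M$ of $F'$-split tori such that the weight projection $\mathrm{pr}:\g_{F'}\to\m=\Lie M$ lies in the $R^h$-algebra generated by $\ad\mathfrak L$. The group $G$ is one. Choose a minimal $M$. It suffices to show that $M^{\mathrm{der}}$ is anisotropic over $F^+$, for then an $F'$-parabolic subgroup with Levi subgroup $M$ is minimal over $F^+$.

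Suppose not. Let $\lambda$ be the coroot of the highest root of a component of the relative root system of $M_{F^+}$. It lies in the coroot lattice $Q^\vee$ of $M$, and its weights on $\m$ lie in $\{0,\pm1,\pm2\}$. Choose $h'$ and $h$ by (i) and (ii), and apply $\mathrm{pr}$ to both. We obtain $h'\in d\lambda+(\m_{F^+})_{>0}$ and $h\in\mathfrak L\cap\m$ with $\alpha(h-h')>0$. After a small perturbation $h$ is regular semisimple in $\m$. It then lies in $\Lie T$ for a maximal $F'$-torus $T$ of $M$.

Let $W$ be the Weyl group of $M$. A $W$-invariant integral polynomial $q$ on $X_*(T)$ extends to an invariant polynomial on $\m$ over an algebraic closure \cite[II, 3.17$'$]{SS}. It takes integral values on $\{\alpha\ge0\}$, because these operators have integral eigenvalues and the weights of $V$ generate $X^*(T)$. Thus $q(h'+\tau(h-h'))$ is integral for $\tau$ in a disc strictly larger than the unit disc. So $q(h)$ has the same residue as $q(h')=q(d\lambda)$. It follows that $h$ reduces to the class modulo $p$ of a cocharacter of $T$ which is conjugate to $\lambda$ in $M$. We call this cocharacter $\lambda$ again.

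Since $R^h$ is henselian and $h$ is $F'$-rational, each element $s$ of the absolute Galois group of $F'$ satisfies
\[s\lambda-\lambda\in pX_*(T).\]
We claim that $s\lambda=\lambda$. Except for adjoint $E_6$, the group $X_*(T)/Q^\vee$ has no $p$-torsion, so $s\lambda-\lambda\in pQ^\vee$. A nonzero element of $Q^\vee$ has pairing at least $2$ with some root of $M$. But $s\lambda-\lambda$ has all pairings at most $4<2p$. This proves the claim in these cases.

For adjoint $E_6$, the tables of \cite{Ti} leave two possibilities. In the first, $M=G$ and $\lambda$ is an absolute coroot. Then $s\lambda-\lambda$ has squared length at most $8$, while nonzero elements of $3X_*(T)$ have squared length at least $12$. In the second, $M$ has type $A_5$ and $\lambda$ has weights $0,\pm2$, which are determined modulo $3$. The claim follows.

So $\lambda$ is defined over $F'$. By Hensel's lemma the characteristic polynomial of $\ad h$ on $\m$ factors over $R^h$ into a polynomial reducing to a power of the variable and one with unit constant term. No nonzero weight of $\lambda$ on $\m$ is divisible by $p$. Hence the projection of $\m$ onto $\Lie Z_M(\lambda)$ is a polynomial in $\ad h$ over $R^h$. This contradicts the minimality of $M$.
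\end{proof}

\section{Regular local rings of dimension 2}\label{s:path}
\subsection{Monomial valuations}
Let $R$ be a regular local ring with parameters $x,y$ and fraction field $F$. In this section and the next, $k$ denotes its residue field. For $r\ge0$ let $w_r$ be the monomial valuation with $w_r(x)=1$ and $w_r(y)=r$. For $g\in R[1/xy]$ the function $r\mapsto w_r(g)$ is concave and piecewise affine.

For $r>0$ we have $\gr R[1/x]=k[x^{\pm1},y]$ and $\bar F=\kappa(y)$, where $\kappa=k(x)$. For $r=0$ the graded ring is $(R/x)[x^{\pm1}]$. In both cases homogeneous ideals are principal. When $r$ is rational we use norms with rational weights.

Take a pair from \ref{pairs} and identify $V=F^d$. Assume that $\omega$ is the wedge product of a basis of $N$ consisting of matrices over $R[1/xy]$.

\begin{lem}\label{disc}
Let $r$ be rational. Every norm on $F^d$ for $w_r$ has an orthogonal basis in $R[1/x]^d$ whose determinant has initial form a unit of $\gr R[1/x]$.
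\end{lem}

\begin{proof}
Let $\beta\le\beta'\le\beta+\eta$ be norms with values in $\eta\Z$. The initial forms for $\beta$ of the vectors with $\beta'>\beta$ span a graded subspace $H$. Any $\beta$-orthogonal basis adapted to $H$ is $\beta'$-orthogonal. Call this an elementary step. Using a common orthogonal basis, any two norms are joined by elementary steps, up to adding a constant.

The standard norm has a basis as required. Given such a basis for $\beta$, the intersection of $H$ with its span over $\gr R[1/x]$ is a graded direct summand. So an invertible homogeneous matrix over this ring makes the basis adapted to $H$. Lift that matrix entrywise.
\end{proof}

A \textit{regular family} on an interval $I$ is a family of norms $\alpha_r$ for $w_r$ with a common orthogonal basis in $R[1/xy]^d$, such that the weights and the valuation of the determinant are affine in $r\in I$. For such a family $\alpha_r(\omega)$ is concave.

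\begin{lem}\label{ann}
Any two norms at rational points $0\le r_1<r_2$ are joined by a regular family.
\end{lem}

\begin{proof}
Apply Lemma \ref{disc} at $r_1$ and keep the weights constant. This gives a regular family. It remains to perform an elementary step at $r_2$, with subspace $H$, without changing $\alpha_{r_1}$.

Let $(e_i)$ be the current basis. Give $x^jy^le_i$ the degree $l+\frac{d}{dr}\alpha_r(e_i)$. By Gaussian elimination, $\gr_{\alpha_{r_2}}V$ has a homogeneous basis adapted to $H$, with coordinates in $k[x^{\pm1},y^{\pm1}]$, whose terms of top degree are independent. Lift it monomial by monomial.

All monomials of a lifted vector have the same value at $r_2$, so those of top degree dominate throughout $(r_1,r_2)$. The new basis is therefore orthogonal for every $\alpha_r$, with affine weights. Hence its determinant has affine valuation. Now change its weights by affine functions vanishing at $r_1$.
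\end{proof}

\begin{lem}\label{PL}
Optimal norms exist at rational $r\ge0$, and $m(r)=m(w_r)$ is concave. On a compact interval with rational ends on which its slopes are bounded, $m$ is piecewise affine with finitely many breaks, all rational. Where $m$ is affine, a regular family joining two optimal norms is optimal at every rational point.
\end{lem}

\begin{proof}
For a fixed basis, maximizing $\alpha(\omega)$ is a linear program whose integer matrix does not depend on the basis. By Lemma \ref{ss} the values are bounded above, uniformly in the basis. They lie in $C^{-1}w_r(F^*)$ for an integer $C$ independent of $r$. So the maximum $m(r)$ exists and lies in this group. Concavity and the last assertion follow from Lemma \ref{ann}.

The chord of $m$ between two Farey neighbours has coefficients in $C^{-1}\Z$. If the slopes are bounded, only finitely many such chords occur. Each rational point has infinitely many Farey neighbours, so one of these chords supports $m$ there. Thus $m$ is a minimum of finitely many rational affine functions.
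\end{proof}

We can therefore cut such an interval into finitely many \textit{edges} $I$. Each edge carries an optimal regular family, in whose basis the nonzero coordinates of $\omega$ have monomial initial forms independent of $r$ in the interior of $I$. The resulting vector $\bar\omega_I$ over $\kappa(y)$ is not unstable. So the family is also optimal at irrational points.

For an irreducible $\phi\in\kappa[y]$, let $\sK(\phi)$ be the completion of $\kappa^{\mathrm{sep}}(y)$ at a prime factor of $\phi$. It is separable over $\kappa(y)$ and has uniformizer $\phi$. For rational $r>0$ and an optimal norm at $w=w_r$, put
\[a(w,\phi)=a(\bar\omega,\sK(\phi)),\qquad a(I)=a(\bar\omega_I,\sK(y)).\]

\begin{lem}\label{P1}
(1) $a(I)$ is at most the slope of $m$ on $I$.

(2) Suppose $\omega$ has coordinates in $R[1/x]$, and let $w$ be the right end of $I$. Then $0\le\deg(\phi)\,a(w,\phi)\le a(I)$.
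\end{lem}

\begin{proof}
(1) The slopes of the weights define a norm over $\sK(y)$. Its value on $\bar\omega_I$ is the slope of $m$, and its initial vector is again $\bar\omega_I$. By Lemma \ref{opt} this norm is optimal. A lattice is a special case of a norm.

(2) By Lemma \ref{disc}, $\bar\omega$ has coordinates in $\kappa[y]$ in a suitable basis. So $a(w,\phi)\ge0$. Let $0\le n\le a(w,\phi)$ be an integer. Modify this lattice at all prime factors of $\phi$. We get a $\kappa^{\mathrm{sep}}[y]$-lattice in which all coordinates of $\bar\omega$ are divisible by $\phi^n$.

The negatives of the slopes of the weights on $I$ define a norm for the valuation $-\deg_y$, with initial vector $\bar\omega_I$. By the usual reduction of polynomial lattices, our lattice has a basis orthogonal for this norm. In the basis of its initial forms, the nonzero coordinates of $\bar\omega_I$ are leading monomials of multiples of $\phi^n$. They are divisible by $y^{n\deg\phi}$.
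\end{proof}

\subsection{The path to a valuation}\label{path}
Let $v$ be a rank one valuation dominating $R$, with algebraic residue extension and $v(x)=1$. Its valuation ring is the union of the quadratic transforms of $R$ along $v$ \cite{Abh}. Put $r=v(y)$. If $r$ is irrational, then $v=w_r$.

Suppose $r$ is rational, with denominator $n$. The initial forms of the elements with $v>w_r$ generate a homogeneous prime $(\phi)$ of $k[x,y]$, different from $(x)$ and $(y)$. Finitely many quadratic transforms along $v$ give a ring $R'$, with parameters $x',y'$ and residue field $k'$, such that
\[x\in x'^{\,n}R'^*,\qquad w_r=\tfrac1n\ord_{x'},\qquad\deg\phi=n[k':k].\]
We call $[w_0,w_r]$ a \textit{segment} and $(w_r,\phi)$ its \textit{corner}. We continue with $R'$, whose segment starts at $w_r$.

If an irrational ratio occurs at some stage, we call $v$ \textit{monomial}. Otherwise we obtain an infinite path of segments. We rescale the valuations and the parameter $r$ on each segment so that the original $x$ always has value $1$. This does not change slopes. Any finite subset of $F$ eventually lies in $R[1/x]$. Discarding an initial part of the path, we assume that the chosen basis of $N$ has entries in $R[1/x]$.

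By Lemma \ref{disc}, an optimal norm extends forward with constant weights without decreasing the value of $\omega$. So $m$ is nondecreasing along the path. It is bounded by $v(f(\omega))/\deg f$, by Lemma \ref{ss}.

Each segment after the first consists of finitely many edges. By concavity we need only bound the slope at its left end, which is a corner $(w,\phi)$. Join optimal norms at $w$ and at a later point by a regular family. The slopes of its weights give a norm over $\sK(\phi)$ whose value on $\bar\omega$ is at least the slope of the chord. Rounding these weights to integers bounds that value by $a(w,\phi)$ plus a constant. Finally $a(w,\phi)$ is finite, by Lemma \ref{P1} applied to the last edge of the preceding segment.

A \textit{vertex} is a corner, or a pair $(w,y)$ where $w$ is a common end of two edges of one segment. Each vertex $(w,\phi)$ has an outgoing edge $I$ and a rank two valuation
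\[\nu(g)=(w(g),\ord_\phi\bar g).\]
Its second component is the derivative of the valuation of $g$ along $I$ at $w$. The weights of the family on $I$ and their slopes define a norm for $\nu$. This norm has initial vector $\bar\omega_I$, so it is optimal.

\begin{prop}\label{end}
Suppose that $m$ is eventually constant along the path, or that $a(I)\le a(w,\phi)$ for all but finitely many vertices $(w,\phi)$ with outgoing edge $I$. Then $a(w,\phi)=0$ at all sufficiently late corners.
\end{prop}

\begin{proof}
The first case follows from Lemma \ref{P1}. In the second case, the same lemma shows that the integers $a(I)\ge0$ are eventually nonincreasing, hence eventually constant. Suppose the constant is positive. Then $\deg\phi=1$ at all late corners. So $v(x')=v(x)$ and $v(y)\ge v(x)$ at these stages, and the path has infinite length. As $m$ has slope at least $1$, it is unbounded, a contradiction.
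\end{proof}

\section{Comparison at a vertex}\label{s:vertex}
We keep the infinite path of \ref{path} and assume $\Char k=p>2$. Let $(w,\phi)$ be a vertex, with outgoing edge $I$ and rank two valuation $\nu$.

\subsection{Simple algebras}
\begin{lem}\label{typeA}
For the pair (a) we have $a(I)=a(w,\phi)$.
\end{lem}

\begin{proof}
The vector $\bar\omega$ at $w$ represents a subalgebra $B$ of $\End(\bar V\otimes\sK(\phi))$. The slopes of the weights on $I$ give a submultiplicative norm $\gamma$ on $B$. Its graded algebra is represented by $\bar\omega_I$.

If $\gr B$ had a nonzero ideal of square zero, the image of that ideal in the underlying module would destabilize $\bar\omega_I$. Hence $\gr B$ is a product of matrix algebras $M_{r_i}(\Delta_i)$ over graded division algebras. Lift the matrix units, using completeness. We get $B=\prod M_{r_i}(D_i)$, where $\gamma$ is a valuation on $D_i$ and $\gr D_i=\Delta_i$.

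For a lattice $\Lambda$, the number $\ord_\Lambda\bar\omega$ is the order of $\bar\omega$ with respect to the top exterior power of $B\cap\End\Lambda$. It is largest when $B\cap\End\Lambda$ is a maximal order. All maximal orders are conjugate to $\prod M_{r_i}(D_i^{\ge0})$ and give the same value. The same description holds for $\bar\omega_I$, with the order generated by $\prod M_{r_i}(\Delta_i^{\ge0})$. A homogeneous basis of the latter order lifts to a basis of the former. So the two maxima agree.
\end{proof}

\subsection{Isotropic groups of the other types}\label{others}
For the rest of the section, $G$ is absolutely almost simple, not of type $A$, and isotropic over $F_w$ for all divisorial $w$.

The wedge product $\omega_0$ of a Chevalley basis of $\g$ over a separable closure is well defined up to sign. So $\omega=c\,\omega_0$ with $c^2\in F^*$. Discarding part of the path, we assume that $c^2$ is a unit of $R[1/x]$, for both pairs (b) and (c), and that $3$ is such a unit if $\Char F=0$. We also assume that the Galois extension which makes $G$ of inner type is \'etale over $R[1/x]$.

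Take a complete extension of $(F,w)$ with the same value group, whose residue field is the completed strict henselization of the residue field of $w$ at the place given by $\phi$. Let $E$ be obtained from it by adjoining $x^{1/n}$, with $n$ prime to $p$ and sufficiently divisible. Then $(E,\nu)$ is maximally complete with separably closed residue field. For $w$, the field $\bar E$ embeds in $\sK(\phi)$. By Lemma \ref{opt}, we may compute $m(w)$, $a(w,\phi)$ and $a(I)$ from optimal norms over $E$, using $\nu$ for the last one.

The field $E$ contains $c$, and $\bar c$ is a unit of $\sK(\phi)$. If $\Char F=0$, then $E$ contains a primitive cube root of unity $\zeta$. By Abhyankar's lemma $G_E$ is of inner type, or else $p=3$ and it has type ${}^3D_4$.

\begin{lem}\label{class}
Either $G_E$ is split, or $p=3$ and $G_E$ is the group attached to a cubic Jordan division algebra $J$ in one of the following ways.
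\[\begin{array}{|c|c|c|}\hline
\text{type}&J&\text{relative root system}\\\hline
{}^3D_4&\text{a cyclic cubic field }J_1&G_2\\
{}^1E_6&(J_1,b)^+&G_2\\
E_7,\ E_8&\text{a first Tits construction }J((J_1,b),b')&A_1,\ G_2\\\hline
\end{array}\]
\end{lem}

\begin{proof}
It suffices to work over the union $E_\infty$ of the fields $E$ for all $n$. This field has $\ell$-cohomological dimension at most $1$ for all $\ell\ne p$. Over its finite extensions, groups of types $A_1,B,C,G_2$ and nontrialitarian groups of type $D$ are therefore quasi-split. By the tables of \cite{Ti}, the only possible nontrivial anisotropic kernels are $2A_2$ in $E_6$, $E_6$ in $E_7$ or $E_8$, and $E_7$ in $E_8$.

We exclude the last case. The kernel $H$ has trivial Tits algebras. So its variety of parabolic subgroups with Levi type $E_6$ has points over a quadratic extension \cite[\S12]{Ga}. Two general such points and their conjugates form a general quadruple. Three general points have stabilizer the automorphism group of an Albert algebra, and a fourth corresponds to a general element of that algebra. The reduced identity component of the stabilizer of the quadruple thus has type $D_4$, and it descends to $E_\infty$. The centralizer in $H$ of one of its maximal tori has semisimple type $3A_1$, so it is isotropic. This is a contradiction.

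The remaining groups come from cubic Jordan division algebras; see \cite{Ti} and \cite[ch.~42]{TW}. Algebras of degree $3$ are cyclic. An Albert algebra over $E_\infty$ has split reduced model, so it is a first Tits construction \cite{PR}. If $p\ne3$, all algebras of degree $3$ split over $E_\infty$, and hence so does $G$.
\end{proof}

\begin{lem}\label{split}
For the pairs (b) and (c), if $G_E$ is split then $m(w)=w(c)$ and $a(w,\phi)=0$. The first equality also holds if $G$ splits over an unramified extension of $(E,w)$.
\end{lem}

\begin{proof}
Use the norm given by the split pair over $\Z$. Then $\bar\omega=\bar c\,\bar\omega_0$ with $\bar\omega_0$ defined over $\mathbb F_p$. By Lemma \ref{ss} over $\mathbb F_p$, some invariant polynomial takes a unit value on $\bar\omega$. So the norm is optimal and $\bar\omega$ has positive order for no lattice.
\end{proof}

\subsection{Parameters for cubic Jordan algebras}
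Let $p=3$ and let $J$ be as in Lemma \ref{class}, of dimension $3^j$. Write $\Nm$, $\Tr$, $\#$, $\times$ for its norm, trace form, adjoint and cross product. Put $\nu(s)=\frac13\nu(\Nm(s))$. For independent $s,t\in J$ the polynomial
\[\Nm(s+Xt)=\Nm(s)+\Tr(s^\#,t)X+\Tr(s,t^\#)X^2+\Nm(t)X^3\]
is irreducible. The residue field of $\nu$ is separably closed of characteristic $3$. So the Newton polygon is a line and the two middle coefficients lie strictly above it. Hence $\nu$ is ultrametric on $J$, and it is a norm because $E$ is maximally complete.

Every element is a multiple of an adjoint, so $\nu(\Tr(s,t))>\nu(s)+\nu(t)$ for nonzero $s,t$. We also have the identities \cite{McC}
\begin{align*}
\Nm(s\times t)&=\Tr(s^\#,t)\Tr(s,t^\#)-\Nm(s)\Nm(t),\\
\{s,t,u\}&=\Tr(s,t)u+\Tr(u,t)s-(s\times u)\times t.
\end{align*}
They show that cross and triple products have value at least the sum of the values of their arguments. Consequently, in an orthogonal basis $(e_i)$ the initial form of $\Nm$ is $\sum\overline{\Nm(e_i)}X_i^3$, which is additive.

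\begin{lem}\label{param}
The presentation of $J$ can be chosen in terms of $z_1,\dots,z_j\in E^*$, whose initial forms for $\nu$ are $3$-independent, as follows. We have $b=z_2$ and $b'=z_3$, and $J_1$ is given by one of
\[X^3=z_1;\qquad X^3=1+z_1,\ \ 0<\nu(z_1)<\tfrac32\nu(3);\qquad X^3-X=z_1,\ \ \nu(z_1)<0.\]
The last form occurs exactly when $\Char F=3$.
\end{lem}

\begin{proof}
Subspaces of $J$ contain best approximations to all elements. Approximating a Kummer or Artin--Schreier generator of $J_1$ by scalars gives one of the stated forms, with $\bar z_1$ not a cube.

Next let $u$ be the generator of $(J_1,b)$ with $u^3=b$, and let $e\in J_1$ be a best approximation to $u$. By additivity, the initial form of $\Nm(u-e)=b-\Nm(e)$ is not that of a norm from $J_1$. So it is $3$-independent of $\bar z_1$. Either we can take $e=0$ and put $z_2=b$, or we replace $b$ by $b/\Nm(e)=1+z_2$ with $\nu(z_2)>0$. The same argument gives $b'=z_3$ or $b'=1+z_3$, with $\bar z_1,\bar z_2,\bar z_3$ independent.

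If $b=1+z_2$, we change the presentation of $(J_1,b)$. For the first form of $J_1$ we exchange the two slots. For the other two we use the standard symbol identities
\[(1+z_1,1+z_2)\simeq\Bigl(1-z_1z_2,\ z_1\frac{1+z_2}{1+z_1}\Bigr),\qquad[z_1,1+z_2)\simeq\Bigl[\frac{z_1z_2}{1+z_2},\ z_2\Bigr).\]
Independence is preserved. The bounds on the new $\nu(z_1)$ hold because the algebra is not split.

Finally, $J((J_1,b),b')\simeq J((J_1,b'),b^{\pm1})$. Indeed, the $\Z/3$-grading by powers of $u$ extends to $J$, and it is a Tits decomposition with degree zero part $(J_1,b')^+$. So the same changes apply to $b'$.
\end{proof}

The presentation provides generators $t_i$ with $\Nm(t_i)=z_i$. By independence and additivity, the elements $U_{t_1}^{i_1}\cdots U_{t_j}^{i_j}(1)$ with $0\le i_1,\dots,i_j\le2$ form an orthogonal basis of $J$, for $\nu$ and hence for $w$. We call it the \textit{monomial basis}.

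\subsection{Wild exceptional groups}
Take the pair (c) and suppose $G_E$ is not split. Let $S$ be a maximal split torus of $G_E$. Write $\g_E=\m\oplus\mathfrak n$, where $\mathfrak n$ is the sum of the root spaces of $S$. Each root space is a copy of $E$ or $J$, and $\m$ acts faithfully on $\mathfrak n$. Let $\alpha$ be the orthogonal sum of the norms $w$ on the root spaces and of the resulting operator norm on $\m$.

\begin{lem}\label{canon}
The norm $\alpha$ is optimal over $(E,w)$.
\end{lem}

\begin{proof}
Call $\beta$ a Lie norm if $\beta([s,t])\ge\beta(s)+\beta(t)$. Its volume is its value on $\omega\in\bigwedge^{\dim\g}\g$. The operator norm of any norm on $V$ restricts to a Lie norm on $N=\g$.

Brackets of root vectors, and their actions on root spaces, are expressed by trace forms, cross products and triple products. So $\alpha$ is a Lie norm, and its operator norm is at least $\alpha$. It therefore suffices to show that no Lie norm has larger volume than $\alpha$.

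For this we may extend the field. After a completed Gauss extension, $J$ is still a division algebra and has the same value group as the base field. The Lie norms of a given volume form a closed convex subset of the building of norms with real weights \cite{BT}. Its point $\beta$ nearest to $\alpha$ is fixed by the stabilizer of $\alpha$ in the group of rational points of $G$.

This stabilizer contains the integral points of $S$, so the weight spaces are orthogonal for $\beta$. It also contains the Weyl elements $n_\gamma(s)$ for $s$ of value $0$ in a root space $\g_\gamma$. Indeed, these permute the root spaces by norm similarities whose multipliers are powers of $\Nm(s)$, up to sign.

Using $n_\gamma(1)$ we get $\beta(1_\gamma)=\beta(1_{-\gamma})$. The relation $[[1_\gamma,1_{-\gamma}],1_\gamma]=\pm2\cdot1_\gamma$ then gives $\beta(1_\gamma)\le0$. The element $n_\gamma(s)n_\gamma(1)^{-1}$ acts on $\g_\gamma$ as $U_s$. Linearizing $U_{s+\tau}$ in the scalar $\tau$, we see that Jordan multiplication by $s$ does not decrease $\beta$. Apply this to $s\cdot1=s$ and $s^{-1}\cdot s=1$. We obtain $\beta=\alpha+\beta(1_\gamma)$ on $\g_\gamma$.

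Thus $\beta\le\alpha$ on $\mathfrak n$, and $\alpha$ and $\beta$ induce the same operator norm on each root space. Since $\beta$ is a Lie norm, $\beta\le\alpha$ on $\m$ as well.
\end{proof}

\begin{prop}\label{wild}
For the pair (c) there is a finite set $\Sigma\subset\Q$ such that every vertex satisfies $m(w)\in\Sigma$ or $a(I)=a(w,\phi)$.
\end{prop}

\begin{proof}
The number $w(c)$ does not depend on the vertex. We put it in $\Sigma$. By Lemma \ref{split} we may assume that $G_E$ is not split, so $p=3$.

Let $K_0=\Q(\zeta)$ and $\pi=1-\zeta$ in characteristic $0$, and let $K_0=\mathbb F_3$ and $\pi=1$ otherwise. By Lemma \ref{param}, $\g_E$ is a specialization of one of finitely many Lie algebras over $K_0(z_1,\dots,z_j)$. Call $z_i$ a Kummer parameter, unless $i=1$ and $J_1$ has the second or third form. In that case put $\delta=w(z_1)$. If all parameters are Kummer, the conditions on $\delta$ below are vacuous.

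Use the monomial bases on $\mathfrak n$. The subspace $\m\subset\End\mathfrak n$ has a Pl\"ucker coordinate of least weighted value for $w$. The corresponding echelon basis of $\m$ is orthogonal. We obtain an $\alpha$-orthogonal basis of $\g_E$, taken from a finite list of universal bases. Its weights are fixed linear forms in the $w(z_i)$. The same forms in the $\nu(z_i)$ define a norm $\tilde\alpha$ for $\nu$.

Multiplying a Kummer parameter by a cube merely rescales these bases. So each nonzero coordinate of $\omega_0$ is a monomial in the Kummer parameters times an element of $K_0(z_1)$, or of $K_0$ if $z_1$ is Kummer. Moreover, the Kummer parameters cancel from its weighted value.

\textit{Case 1: $\delta$ lies outside a certain finite set.} We choose this set, independently of the vertex, so that two conditions hold outside it. First, each of the rational functions above has initial form $\pm\bar\pi^i\bar z_1^l$ for $w$. The weighted values of the coordinates then have the form $iw(\pi)+l'\delta$. Second, two of these values agree only when $iw(\pi)$ and $l'$ both agree.

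The same coordinates of $\omega$ are then leading for $\alpha$ and for $\tilde\alpha$. In both cases $\bar\omega$ is $\bar c\bar\pi^i$ times a vector whose nonzero entries are signed monomials in the initial forms of the $z_i$, and the monomials are the same. The factor $\bar c\bar\pi^i$ is a unit of $\sK(\phi)$.

We claim that $\sK(\phi)$ is isomorphic, as a valued field, to the Laurent series field of its graded ring, in such a way that each $\bar z_i$ goes to its leading monomial. These monomials are $3$-independent. After a multiplicative change by $\GL_j(\Z)$, the elements $\bar z_1,\dots,\bar z_{j-1}$ are units and $\bar z_j$ has some order $n$. By Cohen's theorem, units with $3$-independent residues lie in a coefficient field. If $3\mid n$, choose one containing $\bar z_1,\dots,\bar z_{j-1}$ and $\bar z_j\phi^{-n}$. Otherwise choose one containing $\bar z_1,\dots,\bar z_{j-1}$, and multiply the uniformizer by an $n$-th root of a principal unit. This proves the claim.

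The isomorphism identifies the two initial vectors up to a unit. By Lemma \ref{canon}, the first has invariant $a(w,\phi)<\infty$. So the second is not unstable, and $\tilde\alpha$ is optimal. By Lemma \ref{opt}(3) its invariant is $a(I)$. Hence $a(I)=a(w,\phi)$.

\textit{Case 2: $\delta$ lies in the finite set.} In characteristic $3$ this set can be taken to be $\{0\}$. In that case, and also when $\delta=\frac32w(3)$ in characteristic $0$, the splitting field $J_1$ is unramified for $w$. So $m(w)=w(c)$.

In the remaining cases, pass to the completed Gauss extension $E(\tau)$ with $\nu(\tau)=\frac13\nu(z_1)$. This does not change $\alpha(\omega)$. Replace $1+z_1$ by $(1+z_1)(1+\tau)^3$. The new parameter has initial form $\bar z_1+\bar\tau^3$, so independence persists and the new monomial basis is orthogonal. Now $w$ induces on $K_0(z_1)$ the Gauss valuation of weight $\delta$. So $m(w)=w(c)+\alpha(\omega_0)$ is determined by $\delta$ and by the choice of a universal basis. We add these finitely many values to $\Sigma$.
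\end{proof}

\section{The main theorem}
\begin{proof}[Proof of Theorem \ref{local}]
The union of the $R_n$ is the ring of a valuation $v$ with algebraic residue extension \cite{Abh}. The henselization of $F$ at $v$ is the union of the fields $\Frac R_n^h$. Since $X$ is smooth, it has points over the henselization of $F$ at every divisorial valuation, and hence at every refinement of one.

If $v$ has rank two, its rank one coarsening is centred at a height one prime of some $R_n$, and we are done. Suppose $v$ has rank one. We may assume that $X$ is not a point, and we may change $G$ without changing its adjoint group. We shall verify the hypotheses of Proposition \ref{lift} for some $R_n$ and some $\nu$ refining a divisorial valuation.

For a unitary group we need the following remark. Let $\beta$ be the operator norm on $A$ of an optimal norm, for a rank one valuation. The midpoint of $\beta$ and $\beta\circ\sigma$ is submultiplicative and $\sigma$-invariant, and has the same volume. Used as a norm on $V=A$, it is optimal and equal to its own operator norm on $A$. So we may assume that $\sigma$ is an isometry. The projector $(1-\sigma)/2$ then carries conditions (i) and (ii) from $N$ to $\g$.

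\textit{Case 1: $v$ is not monomial.} We first find a pair and a corner with $a(w,\phi)=0$. In type $A$, use the pair (a), Lemma \ref{typeA} and Proposition \ref{end}. In the other types, if $G_E$ is split at some corner, use the pair (b) and Lemma \ref{split}.

Otherwise $p=3$, and we use the pair (c). If $m(w)\in\Sigma$ at infinitely many vertices, the nondecreasing function $m$ is eventually constant. So Propositions \ref{wild} and \ref{end} give the desired corner in any case. As $F^+\subset E$, Lemma \ref{class} gives the conditions on $G$ required in section \ref{s:lift}.

Let $R'$ and $\nu$ belong to this corner. We may assume that $\sigma$, if present, is defined over $R[1/x]$. Take an optimal norm $\alpha$ at $w$ and a basis $(e_i)$ as in Lemma \ref{disc}. Its determinant is a unit of $R'[1/x']$. Let $\tilde\alpha$ be the norm for $\nu$ with weights $(\alpha(e_i),0)$. Then $\tilde\alpha(\omega)\ge(m(w),0)$. Since $a(w,\phi)=0$, Lemma \ref{opt} shows that no norm over $F^+$ with weights in $\Q\times\Z$ gives a value larger than $(m(w),0)$. Lemma \ref{toral} now gives (i).

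Apply Lemma \ref{disc} to the operator norm on $N$. We get a basis $(n_i)$ whose matrices in the basis $(e_i)$ have entries in $R'[1/x']$. So $\tilde\alpha(n_i)\ge(\alpha(n_i),0)$. Since $\tilde\alpha(\omega)=(m(w),0)$, these are equalities and the $n_i$ are orthogonal for $\tilde\alpha$. In the unitary case $\sigma$ has entries in $R'[1/x']$ in this basis, so it is an isometry for $\tilde\alpha$.

The degree zero part of $\gr_{\tilde\alpha}N$ is thus spanned, over the residue field of $R'$, by the initial forms of elements $x'^{\,l}n_i$ of value $0$. Rescale the $e_i$ by powers of $x'$ so that $0\le\alpha(e_i)<w(x')$. These elements then preserve $\Lambda=\sum R'e_i$. This gives (ii).

\textit{Case 2: $v$ is monomial.} Use the pair (a) in type $A$, and (b) otherwise. Replacing $R$ by a later transform, we have $v=w_\rho$ with $\rho$ irrational, and $\omega$ is defined over $R[1/xy]$. By Lemma \ref{PL}, $\rho$ is interior to an edge. So there is an optimal norm $\alpha$ for $v$, with weights $b_i+c_i\rho$ where $b_i,c_i\in\Q$.

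Choose an orthogonal basis $(n_i)$ of $N$, scaled so that $\alpha(n_i)=0$ whenever $\alpha(n_i)\in v(F^*)$. The entries of the $n_i$ of value $0$ impose finitely many bounds in $v(F^*)$ on differences of weights. This system has a real solution, hence a solution in $v(F^*)$. So in a rescaled basis of $V$ these $n_i$ have entries in the valuation ring of $v$, hence in some $R_n$.

For rational $r$ close to $\rho$, let $\nu=(w_r,\ord_y)$ and let $\tilde\alpha$ have weights $(b_i+c_ir,c_i)$. Then $\nu$ dominates $R_n$. Any finitely many initial forms and inequalities are the same for $(\nu,\tilde\alpha)$ as for $(v,\alpha)$, once $r$ is close enough. In particular $\bar\omega$ is unchanged, so $\tilde\alpha$ is optimal over $F^+$ and Lemma \ref{toral} gives (i). The $n_i$ remain orthogonal, the same ones span the degree zero part, and $\sigma$ remains an isometry. This gives (ii).

In both cases Proposition \ref{lift} completes the proof.
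\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Char k=0$, this is \cite[1.1]{GP}. Let $\Char k>2$. The adjoint group of $G$ is a product of Weil restrictions of absolutely simple groups over finite separable extensions of $F$, and $X$ decomposes accordingly. These extensions are semi-global, and their divisorial valuations restrict to divisorial valuations. So we may assume that $G$ is absolutely simple.

Suppose that $X(F_v)\ne\emptyset$ for all $v\in\Omega$, but $X(F)=\emptyset$. Call a closed point $P$ of a regular projective model \textit{bad} if $X$ has no point over the fraction field $F_P$ of the completed local ring at $P$.

By \cite[5.8]{HHK2}, each component of the special fiber has a dense open subset $U$ such that $X$ has a point over the patching field $F_U$. Since $F_U\subset F_P$ for $P\in U$, there are only finitely many bad points. The patching theorem of \cite[\S4]{GP} holds in every characteristic. It says that $X(F)\ne\emptyset$ if $X$ has points over these fields $F_U$ and over the fields $F_P$ at the remaining closed points. Hence every regular projective model has a bad point.

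Blow up all bad points, and repeat. A bad point of each model lies over a bad point of the preceding one. By K\"onig's lemma there is an infinite sequence of quadratic transforms $R_0\subset R_1\subset\cdots$ consisting of local rings of bad points. Since $R_n^h$ embeds in the completion of $R_n$, this contradicts Theorem \ref{local}.
\end{proof}

\begin{thebibliography}{HHK2}
\bibitem[Abh]{Abh} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956).
\bibitem[BGG]{BGG} K. J. Becher, D. Grimm and P. Gupta, \emph{A local-local principle for quadratic forms over semiglobal fields}, arXiv:2611.21870.
\bibitem[BT]{BT} F. Bruhat and J. Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local}, Bull. Soc. Math. France 112 (1984).
\bibitem[Bu]{Bu} J.-F. Burnol, \emph{Remarques sur la stabilit\'e en arithm\'etique}, Int. Math. Res. Not. (1992).
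\bibitem[CTPS]{CTPS} J.-L. Colliot-Th\'el\`ene, R. Parimala and V. Suresh, \emph{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves}, Comment. Math. Helv. 87 (2012).
\bibitem[FJ]{FJ} C. Favre and M. Jonsson, \emph{The valuative tree}, Lecture Notes in Math. 1853, Springer, 2004.
\bibitem[Ga]{Ga} S. Garibaldi, \emph{Cohomological invariants: exceptional groups and spin groups}, Mem. Amer. Math. Soc. 200 (2009).
\bibitem[GP]{GP} P. Gille and R. Parimala, \emph{A local-global principle for twisted flag varieties}, arXiv:2301.07572.
\bibitem[Gu]{Gu} J. Guhan, \emph{Local-global principles for hermitian spaces over semi-global fields}, arXiv:2203.09651.
\bibitem[HHK1]{HHK1} D. Harbater, J. Hartmann and D. Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. 178 (2009).
\bibitem[HHK2]{HHK2} D. Harbater, J. Hartmann and D. Krashen, \emph{Local-global principles for torsors over arithmetic curves}, Amer. J. Math. 137 (2015).
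\bibitem[He]{He} W. Hesselink, \emph{Uniform instability in reductive groups}, J. Reine Angew. Math. 303/304 (1978).
\bibitem[Ked]{Ked} K. Kedlaya, \emph{Good formal structures for flat meromorphic connections, I: surfaces}, Duke Math. J. 154 (2010).
\bibitem[Kem]{Kem} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[McC]{McC} K. McCrimmon, \emph{The Freudenthal--Springer--Tits constructions of exceptional Jordan algebras}, Trans. Amer. Math. Soc. 139 (1969).
\bibitem[PS]{PS} R. Parimala and V. Suresh, \emph{Local-global principle for unitary groups over function fields of $p$-adic curves}, arXiv:2004.10357.
\bibitem[PR]{PR} H. Petersson and M. Racine, \emph{Reduced models of Albert algebras}, Math. Z. 223 (1996).
\bibitem[RS]{RS} B. S. Reddy and V. Suresh, \emph{Admissibility of groups over function fields of $p$-adic curves}, Adv. Math. 237 (2013).
\bibitem[SS]{SS} T. A. Springer and R. Steinberg, \emph{Conjugacy classes}, in Lecture Notes in Math. 131, Springer, 1970.
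\bibitem[TWa]{TWa} J.-P. Tignol and A. Wadsworth, \emph{Value functions on simple algebras, and associated graded rings}, Springer, 2015.
\bibitem[Ti]{Ti} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9 (1966).
\bibitem[TW]{TW} J. Tits and R. Weiss, \emph{Moufang polygons}, Springer, 2002.
\bibitem[Wu]{Wu} Z. Wu, \emph{Hasse principle for hermitian spaces over semi-global fields}, arXiv:1510.04640.
\end{thebibliography}
\end{document}
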